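\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Optimal regularity of the free boundary]{Optimal $\mathcal C^{1/(1-s)}$ regularity of the free boundary\\ for the one-dimensional porous medium equation\\ with fractional pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Nonlocal conservation laws, fractional pressure, free boundary, optimal regularity, Ole\u{\i}nik condition.}

\begin{abstract}
We prove that the free boundary of a solution of $\partial_t\rho=\partial_x(\rho\,\partial_x(-\Delta)^{-s}\rho)$ on the line, with $0<s<1$, is made of curves of H\"older--Zygmund class $\mathcal C^{1/(1-s)}$, and that this exponent cannot be improved. The initial datum is any probability measure with finite second moment, and the estimates do not depend on it. We assume neither nondegeneracy nor that time is large. The starting point is an Ole\u{\i}nik-type bound on the nonlocal velocity, obtained from a Riccati inequality. A second Riccati inequality gives the optimal growth of the density at the free boundary, and a multiscale expansion converts this growth into regularity in time.
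\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subject of this paper is the nonlocal conservation law
\begin{equation}\label{eq:cl}
\begin{cases}
\partial_t\rho+\partial_x\big(W[\rho]\,\rho\big)=0,&(t,x)\in(0,\infty)\times\R,\\
\rho(0,\cdot)=\rho_0,
\end{cases}
\end{equation}
in which the velocity is the principal value integral
\begin{equation}\label{eq:W}
W[\rho]:=K*\rho,\qquad K(x):=\sign(x)\,|x|^{-\alpha}.
\end{equation}
Throughout, $s\in(0,1)$ is fixed and
\[
\alpha:=2-2s\in(0,2),\qquad \beta:=\frac1{1+\alpha},\qquad \gamma:=\frac2\alpha=\frac1{1-s}.
\]
Up to a positive factor, which a change of time unit removes, $W[\rho]=-\partial_x(-\Delta)^{-s}\rho$. Thus \eqref{eq:cl} is the \emph{porous medium equation with fractional pressure}. The derivative of the nonlocal term is a multiple of $(-\Delta)^{\alpha/2}\rho$:
\begin{equation}\label{eq:L}
\partial_xW[\rho]=L\rho,\qquad L\rho(x):=\alpha\ \mathrm{p.v.}\!\int_\R\frac{\rho(x)-\rho(y)}{|x-y|^{1+\alpha}}\dd y.
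\end{equation}

The equation was studied by Biler, Karch and Monneau \cite{BKM} as a model for dislocations and, in any dimension, by Caffarelli and V\'azquez \cite{CV}. Its theory includes H\"older estimates \cite{CSV}, explicit self-similar solutions \cite{BIK}, rates of convergence towards them \cite{CHSV}, a gradient flow formulation \cite{LMS}, and mean-field limits \cite{BO}. Although the diffusion is nonlocal, solutions propagate with finite speed \cite{CV}, so there is a free boundary. Its regularity is one of the problems raised in V\'azquez's survey \cite{Va}.

We determine this regularity for general solutions in one dimension: \emph{interfaces belong to $\mathcal C^{1/(1-s)}$, and in general to no better class of the H\"older--Zygmund scale}.

For the local equation $\partial_t\rho=\partial_x(\rho\,\partial_x\rho)$, which corresponds to $s=0$, the answer is classical. The Aronson--B\'enilan estimate \cite{AB} says that the velocity $v=-\partial_x\rho$ satisfies
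\[
\partial_xv\le\frac1{3t},
\]
an inequality of the same form as Ole\u{\i}nik's entropy condition. The outer interfaces are locally Lipschitz continuous. They are $C^1$ once they move \cite{CF}, but they may start moving with a corner \cite{ACV}. More recent work on local diffusion, with or without a nonlocal drift, can be found in \cite{LWZ,Zh}.

For $s>0$ there is no general comparison principle for densities, and the speed of an interface depends on the whole solution. When $s=1/2$, the flow is the free convolution with a semicircle law, and Biane \cite{Bi} described the support by complex analysis. For $s\ne1/2$, we know of no published result that identifies the regularity of the interfaces.

We borrow our starting point from the work of Coclite, Colombo, Crippa, De Nitti, Keimer, Marconi, Pflug and Spinolo \cite{CCC} on traffic models with exponential kernel. They estimate $\partial_xW$ instead of $\partial_x\rho$: at an extremum of $\partial_xW$, the nonlocal contribution is controlled by the extremal value itself, and a Riccati inequality results. We run this argument on the particle system associated with \eqref{eq:cl}. There it is also an instance of the interplay between order and homogeneity found by B\'enilan and Crandall \cite{BC}. For earlier bounds on the gaps between particles see \cite{Oe}, and for discrete one-sided estimates for local equations see \cite{DFS,DFM}. In the last part of the proof we assign a time scale to each length scale, an idea that Isett \cite{Is} used for the Euler equations.

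\subsection{Outline}
Section \ref{sec:main} contains the statements and the known facts that we need. We prove the Ole\u{\i}nik-type estimate in Section \ref{sec:ol} and the growth estimate in Section \ref{sec:growth}. The regularity of the interfaces is established in Section \ref{sec:reg} and its optimality in Section \ref{sec:opt}. Section \ref{sec:open} lists some open questions.

\section{Main results}\label{sec:main}

Let $\mathcal P_2$ be the space of probability measures on $\R$ with finite second moment, endowed with the quadratic Wasserstein distance. Other masses are reached by scaling. We identify a measure with its density when it has one. Unless we say otherwise, $c,C>0$ depend only on $s$. For $\phi\in C_c^\infty(\R)$ we have
\[
K*\phi(x)=\int_0^\infty\big(\phi(x-z)-\phi(x+z)\big)z^{-\alpha}\dd z .
\]
For a finite measure $\mu$, $W[\mu]$ is the distribution $\phi\mapsto-\int K*\phi\dd\mu$, so that $\langle\partial_xW[\mu],\phi\rangle=\int L\phi\dd\mu$. If $\phi_r:=r^{-1}\phi(\cdot/r)$, then by scaling
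\begin{equation}\label{eq:ker}
|K*\phi_r(x)|\le C_\phi\,(r+|x|)^{-\alpha},\qquad |L\phi_r(x)|\le C_\phi\,(r+|x|)^{-1-\alpha},
\end{equation}
where $C_\phi$ depends on $s$ and on the support and the $C^2$ norm of $\phi$.

\begin{definition}[Solutions and interfaces]\label{def}
A \emph{solution} of \eqref{eq:cl} is a curve $\rho\in C([0,\infty);\mathcal P_2)$ with $\rho(0)=\rho_0$ and the following properties. On every strip $(\tau,T)\times\R$ with $0<\tau<T<\infty$, $\rho$ is a bounded function, $W:=W[\rho]$ is a locally integrable function, the dissipation $\iint W^2\rho$ is finite, and the equation holds in the sense of distributions.

The \emph{free boundary} at time $t$ is $\Gamma(t):=\partial\supp\rho(t)$. An \emph{interface} on $(0,T)$, with $0<T\le\infty$, is a continuous curve $\zeta:(0,T)\to\R$ such that $\zeta(t)\in\Gamma(t)$ for all $t$ and $\int_{-\infty}^{\zeta(t)}\rho(t,x)\dd x$ is constant.
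\end{definition}

The main results are Theorems \ref{th:reg} and \ref{th:opt}. They rest on two a priori estimates, which we state first.

\begin{theorem}[Ole\u{\i}nik-type inequality for $W$]\label{th:ol}
For every $\rho_0\in\mathcal P_2$, problem \eqref{eq:cl} has exactly one solution. For every $t>0$,
\begin{equation}\label{eq:ol}
\partial_xW(t,\cdot)\le\frac\beta t\qquad\text{in }\mathcal D'(\R),
\end{equation}
and
\begin{equation}\label{eq:bounds}
\|\rho(t)\|_{L^\infty}\le Ct^{-\beta},\qquad \|W(t)\|_{L^\infty}\le Ct^{\beta-1}.
\end{equation}
\end{theorem}

\begin{theorem}[Growth of the density at the free boundary]\label{th:growth}
Let $\zeta$ be an interface on $(0,T)$ of a solution $\rho$. For every $t\in(0,T)$ and a.e.\ $x\in\R$,
\begin{equation}\label{eq:growth}
\rho(t,x)\le C\min\{t,T-t\}^{-\beta(1+\alpha/2)}\,|x-\zeta(t)|^{\alpha/2}.
\end{equation}
\end{theorem}

We write $\Delta_hf(t):=f(t+h)-f(t)$ and denote by $\Delta_h^k$ the $k$-th iterate. A continuous function belongs to the H\"older--Zygmund class $\mathcal C^\gamma$ if $\Delta_h^kf=O(h^\gamma)$ for an integer $k>\gamma$. For non-integer $\gamma$ this class is $C^{\lfloor\gamma\rfloor,\gamma-\lfloor\gamma\rfloor}$. For integer $\gamma$ it is contained in $C^{\gamma-1,\theta}$ for all $\theta<1$.

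\begin{theorem}[Regularity of the free boundary]\label{th:reg}
Let $\rho$ be the solution of \eqref{eq:cl} with datum $\rho_0\in\mathcal P_2$.
\begin{enumerate}
\item For every $T\in(0,\infty)$, each point of $\Gamma(T)$ is the limit as $t\uparrow T$ of an interface on $(0,T)$. If $\rho_0$ has compact support, then $\min\supp\rho(t)$ and $\max\supp\rho(t)$ are interfaces on $(0,\infty)$.
\item Every interface $\zeta$ on $(0,T)$, $T\le\infty$, belongs to $\mathcal C^{1/(1-s)}_{\mathrm{loc}}(0,T)$ and obeys Darcy's law
\begin{equation}\label{eq:darcy}
\zeta'(t)=\int_\R K(\zeta(t)-y)\,\rho(t,y)\dd y,
\end{equation}
where the integral converges absolutely. For every integer $k>\gamma$ and every $\delta>0$,
\begin{equation}\label{eq:reg}
|\Delta_h^k\zeta(t)|\le C(s,k)\,\delta^{\beta-\gamma}\,h^\gamma\qquad\text{whenever }\delta\le t<t+kh\le T-\delta .
\end{equation}
\end{enumerate}
\end{theorem}

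\begin{theorem}[Optimality of the exponent]\label{th:opt}
Let $k>\gamma$ be an integer and let $\varpi:(0,1)\to(0,\infty)$ satisfy $\varpi(h)\to0$ as $h\to0$. There is a probability density $\rho_0\le1$, whose support is a compact interval, such that $\zeta(t):=\max\supp\rho(t)$ satisfies
\[
\sup_{1\le t<t+kh\le2}\ \frac{|\Delta_h^k\zeta(t)|}{\varpi(h)\,h^\gamma}=\infty .
\]
The choice $\varpi(h)=1/|\log h|$ gives an interface that lies in no class $\mathcal C^{\gamma'}([1,2])$ with $\gamma'>1/(1-s)$.
\end{theorem}

\begin{remark}[The exponent]
Interfaces are $C^{1,s/(1-s)}$ for $s<1/2$, and they are $C^n$ as soon as $s>1-1/n$. As $s\to0$ the exponent tends to $1$, in agreement with the corners of \cite{ACV}. The obstruction is a front that catches up with a thin layer of mass ahead of it. Their distance obeys $d'\approx-d^{\,s}$ and so vanishes like $(T_*-t)^{1/(1-s)}$.
\end{remark}

We close this section with two known results. Let $H:=L^2(0,1)$ and let $H_\uparrow$ be the closed cone of nondecreasing functions. The map sending a measure to its quantile function is an isometry of $\mathcal P_2$ onto $H_\uparrow$. Set $w(r):=\int_r^1z^{-\alpha}\dd z$ and
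\[
E(X):=\iint_{m<m'}w\big(X(m')-X(m)\big)\dd m\dd m'\quad\text{for }X\in H_\uparrow,\qquad E:=+\infty\quad\text{elsewhere}.
\]

\begin{theorem}[Gradient flow and particle approximation]\label{th:gf}
\leavevmode
\begin{enumerate}
\item For $X_0\in H_\uparrow$ there is exactly one curve $X(t)=S_tX_0$ in $H$, continuous on $[0,\infty)$ and locally absolutely continuous on $(0,\infty)$, with $X(0)=X_0$ and $-\dot X\in\partial E(X)$ for a.e.\ $t$. The maps $S_t$ form a semigroup of contractions.
\item Let $x_1<\dots<x_N$ solve
\begin{equation}\label{eq:part}
\dot x_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad t\ge0,
\end{equation}
and let $X^N(t)$ equal $x_i(t)$ on $(\frac{i-1}N,\frac iN)$. If $X^N(0)\to X_0$ in $H$, then $X^N(t)\to S_tX_0$ in $H$ for all $t$.
\end{enumerate}
\end{theorem}

Since $w$ is convex and $w(r)\ge1-r$, the functional $E$ is convex and lower semicontinuous. Its domain is dense in $H_\uparrow$, so (1) is Brezis' theorem \cite[Chapter III]{Br}. Item (2) is the deterministic mean-field limit of \cite{BO}. It also follows from Attouch's theorem \cite[Theorem 3.74]{At}: if proper, convex, lower semicontinuous functionals converge in the sense of Mosco and the data converge, then so do the gradient flows. Indeed, \eqref{eq:part} is the gradient flow of $N^{-2}\sum_{i<j}w(x_j-x_i)$, extended by $+\infty$ outside the nondecreasing step functions on the $N$ cells. Weakly convergent monotone functions converge a.e., so Fatou's lemma for $w(r)+r$ gives the lower bound. By Jensen's inequality, the cell averages $P_NX$ form a recovery sequence.

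\begin{lemma}[Poisson formula for an interval, see \cite{Bu,Ge}]\label{lem:poisson}
Let $I=(a_1,a_2)$ be bounded and set $d_I(x):=|x-a_1|\,|x-a_2|$. There is $c_\alpha>0$ such that $L(c_\alpha d_I^{\alpha/2}\mathbf 1_I)=1$ in $I$. Moreover, for every bounded $u\in C^\infty(\R)$ and every $x\in I$,
\[
c_\alpha\inf_ILu\ \le\ \frac{u(x)}{d_I(x)^{\alpha/2}}-\frac{\sin(\pi\alpha/2)}\pi\int_{\R\setminus I}\frac{u(y)\dd y}{d_I(y)^{\alpha/2}|x-y|}\ \le\ c_\alpha\sup_ILu .
\]
\end{lemma}

\begin{remark}[The source solution]\label{rk:source}
Let $U(x):=\beta c_\alpha(r_0^2-x^2)_+^{\alpha/2}$, with $r_0$ chosen so that $\int U=1$. Since $U\in C^{\alpha/2}$, the function $K*U$ is bounded and continuous. By Lemma \ref{lem:poisson} it equals $\beta x$ on $(-r_0,r_0)$. Hence $t^{-\beta}U(t^{-\beta}x)$ is a solution with datum $\delta_0$ \cite{BKM,BIK}. It shows that the constant in \eqref{eq:ol} and the power $\alpha/2$ in \eqref{eq:growth} are sharp. We denote by $B$ the quantile function of $U$.
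\end{remark}

\section{Proof of the Ole\u{\i}nik estimate}\label{sec:ol}

We first connect Definition \ref{def} with the semigroup $S_t$ by a standard convexity argument.

\begin{lemma}[Solutions are gradient flows]\label{lem:gf}
Let $\rho$ be a solution and let $X(t)$ be the quantile function of $\rho(t)$. Then $X(t)=S_tX(0)$. For a.e.\ $t$ we have $\dot X=W(t,X)$ and
\begin{equation}\label{eq:sym}
\int\psi W\rho\dd x=\frac12\iint\big(\psi(x)-\psi(y)\big)K(x-y)\rho(x)\rho(y)\dd x\dd y\qquad\text{for all }\psi\in C_c^\infty(\R).
\end{equation}
\end{lemma}

\begin{proof}
The dissipation is finite, so $X$ is locally absolutely continuous in $H$ for $t>0$ \cite[Theorem 8.3.1]{AGS}. For a.e.\ $t$ the equation gives $\langle\dot X-W(t,X),\phi'(X)\rangle=0$ for all $\phi\in C_c^\infty$. As $\rho(t)$ has no atoms, the functions $\phi'(X)$ are dense in $H$. Hence $\dot X=W(t,X)$.

Because $K$ is odd, \eqref{eq:sym} holds for the mollifications of $\rho(t)$. These converge boundedly a.e.\ and in $L^1\cap L^2$, while their velocities converge in $L^1_{\mathrm{loc}}$. The kernel on the right is bounded by a multiple of $\min\{|x-y|^{1-\alpha},|x-y|^{-\alpha}\}$. We can therefore pass to the limit. A cut-off extends \eqref{eq:sym} to smooth Lipschitz functions $\psi$, since $W\in L^2(\rho)$ and $\iint|x-y|^{1-\alpha}\rho(x)\rho(y)\dd x\dd y<\infty$.

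Write $[Y]:=Y(m')-Y(m)$. Every $Y\in H_\uparrow$ is a nondecreasing function of $X$. By truncation and mollification, it is the limit, in $H$ and a.e., of functions $\psi_j(X)$ with $\psi_j$ smooth, Lipschitz and nondecreasing. Fatou's lemma in \eqref{eq:sym} gives
\[
\langle W(t,X),Y\rangle\ge\iint_{m<m'}[Y]\,[X]^{-\alpha},
\]
and equality holds for $Y=X$. By the convexity of $w$,
\[
E(Y)-E(X)\ge-\iint_{m<m'}[Y-X]\,[X]^{-\alpha}\ge-\langle W(t,X),Y-X\rangle .
\]
Thus $-\dot X\in\partial E(X)$, and Theorem \ref{th:gf} applies.
\end{proof}

\subsection{Ole\u{\i}nik-type estimate for the particle system}
We write $X\preceq Y$ if $Y-X$ is nondecreasing.

\begin{lemma}[Comparison of distances]\label{lem:order}
Let $X_0,Y_0\in H_\uparrow$.
\begin{enumerate}
\item If $X_0\preceq Y_0$, then $S_tX_0\preceq S_tY_0$ for all $t\geq 0$.
\item If $0<\tau<t$, then $t^{-\beta}S_tX_0\preceq\tau^{-\beta}S_\tau X_0$.
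\end{enumerate}
\end{lemma}

\begin{proof}
The gaps $g_i:=x_{i+1}-x_i$ of a solution of \eqref{eq:part} satisfy
\[
\dot g_i=G_i(g):=\frac1N\Big(2g_i^{-\alpha}-\sum_{j\ne i,i+1}\big(d_{ij}^{-\alpha}-(d_{ij}+g_i)^{-\alpha}\big)\Big).
\]
Here $d_{ij}:=\dist(x_j,[x_i,x_{i+1}])$ is a sum of gaps other than $g_i$. Each term of the sum decreases with $d_{ij}$, so $\partial_lG_i\ge0$ for $l\ne i$. If $g_i$ is the smallest gap, the particles on each side contribute at most $\sum_{l\ge1}\big((lg_i)^{-\alpha}-((l+1)g_i)^{-\alpha}\big)=g_i^{-\alpha}$ to the sum. The smallest gap is therefore nondecreasing, and solutions are global. By Kamke's comparison theorem for cooperative systems, componentwise inequalities between the gaps of two solutions are preserved.

Let $z_i:=\dot g_i/g_i$, which is the discrete version of $\partial_xW$, and let $z:=\max_iz_i$. At a maximizing index, the sign of the off-diagonal derivatives and Euler's identity give
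\[
\ddot g_i=\sum_l\partial_lG_i\;g_l\,z_l\le z\sum_l\partial_lG_i\;g_l=-\alpha z\,G_i=-\alpha z^2g_i .
\]
Since $\dot z_i=\ddot g_i/g_i-z_i^2$, we obtain the Riccati inequality
\[
\dot z\le-(1+\alpha)z^2\qquad\text{for a.e. }t>0 .
\]
Hence $z\le\beta/t$, and each $t^{-\beta}g_i(t)$ is nonincreasing.

We apply these facts to the data $P_N(X_0+\mathrm{id}/N)$ and $P_N(Y_0+\mathrm{id}/N)$, which inherit the order of $X_0$ and $Y_0$. Both claims follow from Theorem \ref{th:gf}(2), because $H_\uparrow$ is closed.
\end{proof}

\subsection{Ole\u{\i}nik-type estimate for $W$}

\begin{proof}[Proof of Theorem \ref{th:ol}]
Uniqueness follows from Lemma \ref{lem:gf}. Let $X_0$ be the quantile function of $\rho_0$, and let $\rho(t)$ be the measure with quantile function $X(t):=S_tX_0$.

\textbf{Step 1:} \emph{comparison with the source solution.} By Remark \ref{rk:source} and Lemma \ref{lem:gf}, $S_t0=t^\beta B$. Since $0\preceq X_0$,
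\begin{equation}\label{eq:lower}
t^\beta B\preceq X(t).
\end{equation}
As $B'=1/U(B)\ge1/U(0)$, this gives $\rho(t)\le U(0)t^{-\beta}$.

Until the end of Step 3, assume that $X_0$ is Lipschitz continuous. Then $X_0\preceq\tau^\beta B$ for some $\tau>0$, whence $X(t)\preceq(t+\tau)^\beta B$. So $X(t)$ is a locally bi-Lipschitz map of $(0,1)$ onto a bounded interval $(a,b)$. The quantities $\rho(t,X)=1/\partial_mX$, $b-X$ and $X-a$ are comparable to $U(B)$, $r_0-B$ and $r_0+B$, respectively. Therefore
\begin{equation}\label{eq:two}
c_1\dist(x,\{a,b\})^{\alpha/2}\le\rho(t,x)\le C_1\dist(x,\{a,b\})^{\alpha/2}\qquad\text{a.e. in }(a,b),
\end{equation}
with constants that depend on $\tau$ and are locally uniform in $t>0$.

\textbf{Step 2:} \emph{the estimate inside the support.} Fix $t$ at which $-\dot X\in\partial E(X)$, and let $\phi\in C_c^\infty(a,b)$. For small $|\theta|$, $\rho-\theta\phi'$ is a probability density. Its quantile function satisfies $X_\theta(m)=X\big(m+\theta\phi(X_\theta(m))\big)$, so $(X_\theta-X)/\theta\to\phi(X)\,\partial_mX$ boundedly a.e. Moreover,
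\[
E(X_\theta)=\frac12\iint w(|x-y|)\,(\rho-\theta\phi')(x)\,(\rho-\theta\phi')(y)\dd x\dd y
\]
is a polynomial in $\theta$. Since $\partial_xw(|x|)=-K$, its derivative at $0$ is $-\langle W,\phi\rangle$. We use $E(X_\theta)-E(X)\ge-\langle\dot X,X_\theta-X\rangle$ for both signs of $\theta$ and find
\[
\langle W,\phi\rangle=\int_0^1\dot X\,\phi(X)\,\partial_mX\dd m .
\]
In other words, $W=\dot X\circ X^{-1}$ in $(a,b)$. By Lemma \ref{lem:order}(2), $\dot X-\beta X/t$ is nonincreasing in $m$. This is \eqref{eq:ol} in $(a,b)$.

\textbf{Step 3:} \emph{the estimate on the whole line.} Outside $[a,b]$ we have $\partial_xW<0$ by \eqref{eq:L}. Let $\phi\in C_c^\infty(\R)$, and let $\chi^r$ be a standard cut-off at scale $r$ that equals $1$ near $b$. By \eqref{eq:ker} and \eqref{eq:two}, $|\langle\partial_xW,\phi\chi^r\rangle|$ is bounded by a multiple of
\[
r\int_0^\infty(r+z)^{-1-\alpha}z^{\alpha/2}\dd z=Cr^{1-\alpha/2},
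\]
which tends to $0$ with $r$. The same is true at $a$. Hence \eqref{eq:ol} holds in $\mathcal D'(\R)$.

\textbf{Step 4:} \emph{general data.} Inequality \eqref{eq:ol} says that $\int L\phi\dd\rho(t)\le\frac\beta t\int\phi$ for $\phi\ge0$, and this is stable under narrow convergence. Since $S_t$ is a continuous semigroup of contractions and Lipschitz functions are dense in $H_\uparrow$, it holds for all $t>0$ and all $X_0$.

Thus $W(t,x)-\beta x/t$ is a nonincreasing function of $x$. Let $\eta\in C_c^\infty(0,1)$ be nonnegative with unit integral. By \eqref{eq:ker},
\[
W\le W*\eta_r+\beta r/t\le Cr^{-\alpha}+\beta r/t .
\]
The choice $r=t^\beta$ gives the upper bound on $W$ in \eqref{eq:bounds}, and the lower bound is symmetric.

If $X_0$ is Lipschitz, the identity $\dot X=W(t,X)$ of Step 2 shows that $\rho$ solves \eqref{eq:cl}. In general, approximate $X_0$ by Lipschitz data. For each $t>0$ the densities converge weakly-$*$ in $L^\infty$. By \eqref{eq:ol} and \eqref{eq:bounds}, the velocities are bounded in $\mathrm{BV}_{\mathrm{loc}}$, so they converge in $L^1_{\mathrm{loc}}$. The equation passes to the limit, and the dissipation is finite by \eqref{eq:bounds}.
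\end{proof}

\section{Proof of the growth estimate}\label{sec:growth}

\subsection{Vacuum intervals and interfaces}
Let $\rho$ be a solution and set $M(t,x):=\int_{-\infty}^x\rho(t,y)\dd y$ for $t>0$. For $m\in[0,1]$ let
\[
a_m(t):=X(t,m-),\qquad b_m(t):=X(t,m+),\qquad J_m(t):=\{x:M(t,x)=m\}=[a_m(t),b_m(t)]\cap\R,
\]
with $a_0:=-\infty$ and $b_1:=+\infty$. The complement of $\supp\rho(t)$ is the union of the interiors of the sets $J_m(t)$.

From $\dot X=W(t,X)$ and \eqref{eq:bounds} we get $\|X(t)-X(\tau)\|_{L^\infty}\le C|t^\beta-\tau^\beta|$. So each of $a_m,b_m$ is either always infinite, or continuous on $[0,\infty)$ and locally Lipschitz for $t>0$. By \eqref{eq:ol}, $W(t,\cdot)$ has one-sided limits everywhere, with $W(t,x-)\ge W(t,x+)$. We integrate $\dot X=W(t,X)$ in time and let the label tend to $m$ from either side. For finite endpoints this gives
\begin{equation}\label{eq:ends}
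a_m'=W(t,a_m-),\qquad b_m'=W(t,b_m+)\qquad\text{for a.e. }t .
\end{equation}

\begin{lemma}[Vacuum trajectories]\label{lem:vac}
Let $T'>0$, $x\notin\supp\rho(T')$ and $m:=M(T',x)$. The problem $\xi'=W(t,\xi)$, $\xi(T')=x$, has a solution on $(0,T']$ with $\xi(t)\in J_m(t)$ and $\dist(\xi(t),\supp\rho(t))\ge\dist(x,\supp\rho(T'))$.
\end{lemma}

\begin{proof}
In the open set $\{a_m(t)<x<b_m(t)\}$, the function $W$ is continuous, and it is smooth and decreasing in $x$. As long as $\xi$ stays in this set, \eqref{eq:ends} gives $a_m'\ge\xi'\ge b_m'$ for the finite endpoints. The distances from $\xi$ to the endpoints therefore do not decrease backward in time, and the solution extends to $(0,T']$.
\end{proof}

In particular, the times at which $J_m(t)$ has positive length form an interval $(0,T_m)$, with $T_m\in[0,\infty]$. An interface with mass $m$ on its left is at each time an endpoint of $J_m(t)$. By continuity, it coincides with $a_m$ throughout or with $b_m$ throughout.

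\begin{proof}[Proof of Theorem \ref{th:reg}(1)]
A finite endpoint of $J_m$ is an interface on $(0,T_m)$. This proves the second assertion. It also proves the first one when $x_0\in\Gamma(T)$ is an endpoint of a vacuum interval. Otherwise, $J_m(T)=\{x_0\}$ for $m=M(T,x_0)\in(0,1)$, and there are labels $m_j\to m$, $m_j\ne m$, with $T_{m_j}>T$. Up to a subsequence and a reflection, $m_j\downarrow m$. For $0<t\le T$ we then have $b_m(t)=\lim_ja_{m_j}(t)\in\Gamma(t)$, since $\Gamma(t)$ is closed. So $b_m$ is the required interface.
\end{proof}

\subsection{A Riccati inequality along vacuum trajectories}
Set
\[
q:=1+\frac\alpha2,\qquad p:=1+\frac{3\alpha}4,\qquad\text{so that}\qquad 2p=q+1+\alpha .
\]
The next lemma shows that a trajectory cannot stay in the vacuum for long if much mass lies close to it.

\begin{lemma}[Mass near a vacuum trajectory]\label{lem:Q}
Let $\xi$ be as in Lemma \ref{lem:vac}. For $0<t<T'$,
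\[
Q(t):=\int_\R|y-\xi(t)|^{-q}\rho(t,y)\dd y\le C\big(t\log(T'/t)\big)^{-q\beta}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:ol}, $\nu:=\beta/t-\partial_xW(t,\cdot)$ is a nonnegative measure. Let $I_y$ be the open interval with endpoints $\xi(t)$ and $y$. The function $Q=\int_0^1|X-\xi|^{-q}\dd m$ is locally Lipschitz, and for a.e.\ $t$
\begin{equation}\label{eq:Qdot}
Q'=-\frac{q\beta}tQ+q\int|y-\xi|^{-q-1}\,\nu(I_y)\,\rho(t,y)\dd y .
\end{equation}
Fix such a time and translate so that $\xi(t)=0$.

\textbf{Step 1:} \emph{choice of a scale.} Let $\Lambda:=\sup_{r>0}r^{-p}\int_{-r}^r\rho$. This number is positive and finite, because $\rho$ vanishes near $0$. We have
\begin{equation}\label{eq:QL}
Q\le q\int_0^\infty r^{-q-1}\min\{\Lambda r^p,1\}\dd r=C\Lambda^{q/p}.
\end{equation}
Choose $r$ with $\int_{-r}^r\rho\ge\frac34\Lambda r^p$. Since $\int_{-r/2}^{r/2}\rho\le\frac12\Lambda r^p$, we may assume after a reflection that
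\begin{equation}\label{eq:shell}
\int_{r/2}^r\rho\ge\tfrac18\Lambda r^p .
\end{equation}

\textbf{Step 2:} \emph{compression at this scale.} We claim that
\begin{equation}\label{eq:hopf}
\nu\big((0,r/2)\big)\ge c\,\Lambda r^{p-\alpha}.
\end{equation}
Let $f(y):=\rho(ry)/(\Lambda r^{p-1})$. Then $\int_{-R}^Rf\le R^p$ for all $R>0$, and $\int_{1/2}^1f\ge1/8$. Moreover $Lf\ge-\tilde\nu$, where $\tilde\nu$ is the rescaled measure, for which
\[
\tilde\nu\big((0,1/2)\big)=\nu\big((0,r/2)\big)/(\Lambda r^{p-\alpha}).
\]
Let $u$ be the convolution of $f$ with a standard mollifier supported in $(-\lambda,\lambda)$, where $\lambda\le1/16$. On $I:=(\lambda,1/4)$ we have $Lu\ge-C\lambda^{-1}\tilde\nu((0,1/2))$. Also $u\ge0$, $\int_{1/4}^2u\ge1/8$ and $u(2\lambda)\le C\lambda^{p-1}$. The lower bound of Lemma \ref{lem:poisson} at $x=2\lambda$ yields
\[
C\lambda^{3\alpha/4}\ge u(2\lambda)\ge c\lambda^{\alpha/2}-C\lambda^{-1}\tilde\nu\big((0,1/2)\big).
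\]
Fixing $\lambda$ small, depending only on $s$, proves \eqref{eq:hopf}.

\textbf{Step 3:} \emph{conclusion.} By \eqref{eq:shell} and \eqref{eq:hopf}, the integral in \eqref{eq:Qdot} is at least $c\Lambda^2r^{2p-q-1-\alpha}=c\Lambda^2$. By \eqref{eq:QL}, $\Lambda^2\ge cQ^{2p/q}=cQ^{1+1/(q\beta)}$. Therefore $Z:=Q^{1/(q\beta)}$ satisfies
\[
Z'\ge cZ^2-\frac Zt,\qquad\text{that is,}\qquad\Big(\frac1{tZ}\Big)'\le-\frac ct .
\]
Integrating from $t$ to $T'$ gives $1/(tZ(t))\ge c\log(T'/t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:growth}]
Let $m$ be the mass on the left of $\zeta$. Set $\delta:=\min\{t,T-t\}$ and $T':=t+\delta/2$, so that $t\log(T'/t)\ge\delta/4$. Choose $x_j\notin\supp\rho(T')$ with $x_j\to\zeta(T')$, and let $\xi_j$ be the corresponding vacuum trajectories. The points $\xi_j(t)$ are bounded by \eqref{eq:bounds}, and $M(t,\xi_j(t))=M(T',x_j)\to m$. A subsequence thus converges to some $\bar x\in J_m(t)$. Lemma \ref{lem:Q} and Fatou's lemma give
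\[
\int|y-\bar x|^{-q}\rho(t,y)\dd y\le C\delta^{-q\beta}.
\]

Suppose that $a:=a_m(t)$ is finite. As $\rho(t)$ vanishes on $(a,\bar x)$, we also have $\int_a^\infty(y-a)^{-q}\rho\dd y\le C\delta^{-q\beta}$. Let $R:=t^\beta$ and $I:=(a-2R,a)$. The mollifications of $\rho(t)$ satisfy $Lu\le\beta/t$. We apply the upper bound of Lemma \ref{lem:poisson} to them and pass to the limit by dominated convergence. For $x\in(a-R,a)$ and $y>a$ we have
\[
d_I(x)\le2R(a-x),\qquad d_I(y)\ge2R(y-a),\qquad |x-y|\ge y-a .
\]
The half-line $y<a-2R$ contributes at most $C\|\rho(t)\|_{L^\infty}R^{-\alpha}$ to the integral. Hence, for a.e.\ $x\in(a-R,a)$,
\[
\frac{\rho(t,x)}{(a-x)^{\alpha/2}}\le C\Big(\frac{R^{\alpha/2}}t+\frac{\|\rho(t)\|_{L^\infty}}{R^{\alpha/2}}+\int_a^\infty\frac{\rho(t,y)}{(y-a)^q}\dd y\Big)\le C\big(t^{-q\beta}+\delta^{-q\beta}\big).
\]
For $x\le a-R$ the same bound follows from \eqref{eq:bounds}. The argument on the right of $b_m(t)$ is symmetric. Thus $\rho(t,x)\le C\delta^{-q\beta}\dist(x,J_m(t))^{\alpha/2}$, which implies \eqref{eq:growth} because $\zeta(t)\in J_m(t)$.
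\end{proof}

\section{Proof of the regularity of the interfaces}\label{sec:reg}

In this section, $\zeta$ is an interface on $(0,T)$.

\begin{lemma}[Darcy's law]\label{lem:darcy}
For $0<t<T$, both limits $W(t,\zeta(t)\pm)$ equal the integral in \eqref{eq:darcy}. Moreover, $\zeta\in C^1(0,T)$ and \eqref{eq:darcy} holds.
\end{lemma}

\begin{proof}
By \eqref{eq:growth}, the integral converges absolutely, locally uniformly in $t$, so it is continuous in $t$. The one-sided limits of $W$ are the limits as $r\to0$ of
\[
W*\eta_r(\zeta)=\int(K*\eta_r)(\zeta-y)\rho(y)\dd y,
\]
where the mollifier $\eta$ is supported on one side of $0$. By \eqref{eq:ker} and dominated convergence, both equal the integral in \eqref{eq:darcy}. The conclusion follows from \eqref{eq:ends}.
\end{proof}

Fix $\delta>0$ and let $A:=C\delta^{-q\beta}$, with $C$ as in \eqref{eq:growth}. For $t/A\in[\delta,T-\delta]$ define
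\[
\tilde\zeta(t):=\zeta(t/A),\qquad\varrho(t,y):=A^{-1}\rho\big(t/A,\tilde\zeta(t)+y\big),\qquad V:=K*\varrho .
\]
Then $\varrho$ and $V$ are bounded, $\varrho$ has finite mass, and
\begin{equation}\label{eq:frame}
0\le\varrho(t,y)\le|y|^{\alpha/2},\qquad\partial_t\varrho+\partial_y\big((V-V(t,0))\varrho\big)=0,\qquad\tilde\zeta'=V(t,0).
\end{equation}
Using a nonnegative even partition of unity, we write
\[
K=\sum_{\lambda\in2^{\mathbb Z}}K_\lambda,\qquad K_\lambda(z)=\lambda^{-\alpha}\kappa(z/\lambda),
\]
where $\kappa$ is smooth, odd and supported in $\{1/2\le|z|\le2\}$. We will differentiate the pieces $K_\lambda*\varrho(t,0)$ of the speed repeatedly in time. Each derivative introduces one more particle at a new scale, and we record the scales on a tree.

\subsection{Multiscale averages}
A \emph{tree} with vertices $0,1,\dots,n$ assigns to each $j\in\{1,\dots,n\}$ a parent $\pi(j)\in\{0,\dots,j-1\}$ and a length $\ell_j\in2^{\mathbb Z}$. The edge $j$ joins $j$ to $\pi(j)$. Define
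\[
R_0:=0,\qquad R_j:=\max\{R_{\pi(j)},\ell_j\},\qquad\omega_j:=R_j^{\alpha/2}\ell_j^{-\alpha},\qquad\Omega:=\max_{1\le j\le n}\omega_j .
\]
We call $\Omega$ the \emph{frequency} of the tree. One may think of $\omega_j$ as the rate at which the flow deforms a segment of length $\ell_j$ at distance $R_j$ from the interface. For $y\in\R^n$ set $y_0:=0$ and $u_j:=(y_j-y_{\pi(j)})/\ell_j$. The \emph{average} of $F\in C_c^\infty(\R^n)$ over the tree is
\[
\cO(t):=\int_{\R^n}F(u)\dd\mu,\qquad\dd\mu:=\prod_{j=1}^n\frac{\varrho(t,y_j)\dd y_j}{\ell_jR_j^{\alpha/2}} .
\]
A family $\mathcal B\subset C_c^\infty(\R^n)$ is \emph{bounded} if its members are supported in a common compact set and their derivatives of each order are uniformly bounded. If $F\in\mathcal B$, then $|y_j|\le C_{\mathcal B}R_j$ on the support of the integrand. Since $\prod_j\ell_j^{-1}\dd y_j=\dd u$, the first property in \eqref{eq:frame} gives
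\begin{equation}\label{eq:O}
|\cO(t)|\le C_{\mathcal B}\qquad\text{for all trees and all }F\in\mathcal B .
\end{equation}

Suppose that we attach a new vertex to $i\in\{0,\dots,n\}$ by an edge of length $\lambda$. The rate of the new edge is
\[
\omega_{i,\lambda}:=\max\{R_i,\lambda\}^{\alpha/2}\lambda^{-\alpha},
\]
and the new tree has frequency $\max\{\Omega,\omega_{i,\lambda}\}$. From the definitions,
\begin{equation}\label{eq:rates}
2^{\alpha/2}\le\frac{\omega_{i,\lambda/2}}{\omega_{i,\lambda}}\le2^\alpha,\qquad\omega_{0,\lambda}=\lambda^{-\alpha/2},\qquad\omega_{i,\ell_j}=\omega_j\quad\text{if }i\in\{j,\pi(j)\}.
\end{equation}

\begin{lemma}[Derivative of an average]\label{lem:tree}
For every bounded family $\mathcal B\subset C_c^\infty(\R^n)$ there is a bounded family $\mathcal B'\subset C_c^\infty(\R^{n+1})$, depending only on $\mathcal B$ and $s$, with the following property. For every tree and every $F\in\mathcal B$, the average $\cO$ is Lipschitz continuous and, for a.e.\ $t$,
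\begin{equation}\label{eq:tree}
\cO'=\sum_{i=0}^n\sum_{\lambda\in2^{\mathbb Z}}\omega_{i,\lambda}\min\Big\{1,\Big(\frac\Omega{\omega_{i,\lambda}}\Big)^\gamma\Big\}\,\cO_{i,\lambda}.
\end{equation}
Here $\cO_{i,\lambda}$ is the average of a time-independent member of $\mathcal B'$ over the tree with a new edge of length $\lambda$ attached to $i$.
\end{lemma}

\begin{proof}
By the continuity equation in \eqref{eq:frame}, $\cO$ is Lipschitz and
\[
\cO'=\sum_{j=1}^n\int\partial_jF(u)\,\frac{V(y_j)-V(y_{\pi(j)})}{\ell_j}\dd\mu .
\]
Each term containing $V(y_i)$ can be written as an absolutely convergent integral against $K$. For $i\ge1$ we use \eqref{eq:sym} in the variable $y_i$, and for $i=0$ we use Lemma \ref{lem:darcy}. We insert $K=\sum K_\lambda$ and undo the symmetrization for each $\lambda$. This gives the absolutely convergent series
\begin{equation}\label{eq:series}
\cO'=\sum_\lambda\sum_{j=1}^n\iint\partial_jF(u)\,\frac{K_\lambda(y_j-z)-K_\lambda(y_{\pi(j)}-z)}{\ell_j}\,\varrho(z)\dd z\dd\mu .
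\end{equation}
Fix $\lambda$. If $z$ is regarded as a new vertex attached to $i$, its coordinate is $v:=(z-y_i)/\lambda$, and the measure $\mu_{i,\lambda}$ of the new tree satisfies
\[
\varrho(z)\dd z\dd\mu=\lambda^{1+\alpha}\,\omega_{i,\lambda}\dd\mu_{i,\lambda}.
\]
Call the edge $j$ \emph{short} if $\ell_j\le\lambda$, and \emph{long} otherwise.

For a short edge $j$, we attach $z$ to $i=\pi(j)$. The corresponding term of \eqref{eq:series} is $\omega_{i,\lambda}$ times the average of
\[
\partial_jF(u)\,u_j\int_0^1\kappa'\Big(\sigma\frac{\ell_j}\lambda u_j-v\Big)\dd\sigma .
\]
These functions form a bounded family. By \eqref{eq:rates}, $\omega_{i,\lambda}\le\omega_{i,\ell_j}\le\Omega$, so the term has the required form.

For the long edges, we split the difference in \eqref{eq:series} and collect all terms that contain $K_\lambda(y_i-z)$ for a given $i$. Attaching $z$ to $i$, their sum is
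\begin{equation}\label{eq:long}
\omega_{i,\lambda}\int\kappa(-v)\;e\cdot\nabla F(u)\dd\mu_{i,\lambda}.
\end{equation}
Here $e\in\R^n$ has components $e_j=\lambda/\ell_j$ if $j$ is long and $j=i$, $e_j=-\lambda/\ell_j$ if $j$ is long and $\pi(j)=i$, and $e_j=0$ otherwise. We write $\omega:=\omega_{i,\lambda}$ and distinguish three cases.

\textbf{Case 1:} $\omega\le\Omega$. Since $|e_j|\le1$, the term \eqref{eq:long} already has the required form.

\textbf{Case 2:} $\omega>\Omega$ \emph{and} $i=0$. If $\pi(j)=0$, then $\lambda/\ell_j=(\omega_j/\omega)^{2/\alpha}\le(\Omega/\omega)^\gamma$ by \eqref{eq:rates}. The vector $e$ thus supplies the required factor.

\textbf{Case 3:} $\omega>\Omega$ \emph{and} $i\ge1$. Every edge $j$ with endpoint $i$ satisfies $\omega_{i,\ell_j}\le\Omega<\omega_{i,\lambda}$. By \eqref{eq:rates}, all these edges are long and
\[
|e_j|=\lambda/\ell_j\le(\Omega/\omega)^{1/\alpha}.
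\]
The exchange of $y_i$ and $z$ preserves $\mu_{i,\lambda}$. Since all edges at $i$ are long, it acts as $(u,v)\mapsto(u+ve,-v)$. As $\kappa$ is odd, the integrand in \eqref{eq:long} can be replaced by
\[
\tfrac12\kappa(-v)\;e\cdot\big(\nabla F(u)-\nabla F(u+ve)\big)=\tfrac12v\,\kappa(v)\int_0^1e\cdot\nabla^2F(u+\sigma ve)\,e\dd\sigma .
\]
This is $(\Omega/\omega)^{2/\alpha}=(\Omega/\omega)^\gamma$ times a member of a bounded family.

Adding the at most $n+1$ contributions with the same pair $(i,\lambda)$ gives \eqref{eq:tree}.
\end{proof}

\subsection{Finite differences}
All finite differences below involve only times for which \eqref{eq:frame} holds.

\begin{lemma}[Time regularity of the averages]\label{lem:diff}
Let $k\ge0$ be an integer, let $\theta\in[0,k]$ satisfy $\theta<\gamma$, and let $\mathcal B\subset C_c^\infty(\R^n)$ be bounded. For every tree and every $F\in\mathcal B$,
\[
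|\Delta_h^k\cO|\le C(s,k,\theta,\mathcal B)\,(\Omega h)^\theta .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:rates}, for $1\le\theta<\gamma$ and each $i$, comparison with geometric series gives
\begin{equation}\label{eq:sum}
\sum_{\lambda:\ \omega_{i,\lambda}\le\Omega}\omega_{i,\lambda}\,\Omega^{\theta-1}+\sum_{\lambda:\ \omega_{i,\lambda}>\Omega}\Omega^\gamma\,\omega_{i,\lambda}^{\theta-\gamma}\le C(s,\theta)\,\Omega^\theta .
\end{equation}
With $\theta=1$, this and \eqref{eq:O} show that the series \eqref{eq:tree} converges uniformly.

We argue by induction on $k$, for all $n$ and $\mathcal B$ at once. For $\theta=0$, and in particular for $k=0$, the claim follows from \eqref{eq:O}. Let $k\ge1$ and $\theta\ge1$. We write $\Delta_h^k\cO(t)=\int_0^h\Delta_h^{k-1}\cO'(t+\tau)\dd\tau$ and insert \eqref{eq:tree}. The induction hypothesis bounds $|\Delta_h^{k-1}\cO_{i,\lambda}|$ by a multiple of $(\max\{\Omega,\omega_{i,\lambda}\}\,h)^{\theta-1}$. Then \eqref{eq:sum} gives the claim. The range $0<\theta<1$ follows from the cases $\theta=0$ and $\theta=1$.
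\end{proof}

\begin{proof}[Proof of Theorem \ref{th:reg}(2)]
Darcy's law is Lemma \ref{lem:darcy}. Let $\cO_\lambda$ be the average of $-\kappa$ over the tree with a single edge of length $\lambda$. Its frequency is $\Omega_\lambda=\lambda^{-\alpha/2}$, and
\[
\tilde\zeta'=\sum_\lambda K_\lambda*\varrho(t,0)=\sum_\lambda\lambda^{1-\alpha/2}\,\cO_\lambda=\sum_\lambda\Omega_\lambda^{1-\gamma}\,\cO_\lambda .
\]
The series converges uniformly, by \eqref{eq:frame} for small $\lambda$ and by the finiteness of the mass for large $\lambda$. Since $k>\gamma$, we can choose $\theta\le k-1$ with $\gamma-1<\theta<\gamma$. Lemma \ref{lem:diff}, with exponents $0$ and $\theta$, gives
\[
|\Delta_h^k\tilde\zeta|\le C(s,k)\,h\sum_\lambda\Omega_\lambda^{1-\gamma}\min\{1,(\Omega_\lambda h)^\theta\}\le C(s,k)\,h^\gamma .
\]
In the original time variable this reads $|\Delta_h^k\zeta|\le C(s,k)(Ah)^\gamma$. Since $q\beta\gamma=\gamma-\beta$, we obtain \eqref{eq:reg}.
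\end{proof}

\section{Proof of the optimality}\label{sec:opt}

For a compactly supported datum $\mu$, let $X_\mu(t)$ be the quantile function of the solution and $\zeta_\mu(t)$ the maximum of its support. An \emph{outer trajectory} of $\mu$ is a continuous function $\xi\ge\zeta_\mu$ on $[0,\infty)$ such that
\begin{equation}\label{eq:outer}
\xi(t)=\xi(0)+\int_0^t\int_0^1\big(\xi(\tau)-X_\mu(\tau,m)\big)^{-\alpha}\dd m\dd\tau .
\end{equation}
By \eqref{eq:darcy}, $\zeta_\mu$ is an outer trajectory. By \eqref{eq:lower}, the integrand is at most $\tau^{-\alpha\beta}(r_0-B(m))^{-\alpha}$, which is integrable on $(0,t)\times(0,1)$. The integrand also decreases with $\xi$, so an outer trajectory is determined by $\xi(0)$.

\begin{lemma}[Approximation of outer trajectories]\label{lem:approx}
Let $\mu_j\to\mu$ narrowly, with supports in a fixed compact set, and let $\zeta_{\mu_j}(0)\to b$. Then $\zeta_{\mu_j}$ converges locally uniformly on $[0,\infty)$ to the outer trajectory of $\mu$ that starts at $b$.
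\end{lemma}

\begin{proof}
The bound on the integrand in \eqref{eq:outer} makes the curves $\zeta_{\mu_j}$ equicontinuous. By Theorem \ref{th:gf}, $X_{\mu_j}(t)\to X_\mu(t)$ in $H$, uniformly in $t$. Every limit point $\xi$ therefore satisfies $\xi\ge\zeta_\mu$ and, by dominated convergence, \eqref{eq:outer} with $\xi(0)=b$. Such a curve is unique.
\end{proof}

Let $\mathcal N$ be the set of probability densities that are positive step functions on some interval $[0,b]$ and vanish elsewhere. Their quantile functions are Lipschitz, so \eqref{eq:two} applies. We fix $k$ and $\varpi$ as in Theorem \ref{th:opt}.

\begin{lemma}[A trajectory caught by the front]\label{lem:caught}
Let $\mu\in\mathcal N$, $T\in(1,2]$ and $j\in\mathbb N$. There are an outer trajectory $\xi$ of $\mu$ and an interval $[t,t+kh]\subset(1,T)$ such that
\[
\xi=\zeta_\mu\ \text{ on }[T,\infty),\qquad|\Delta_h^k\xi(t)|\ge j\,\varpi(h)h^\gamma .
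\]
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\mu$. For $d\ge0$, the equation for an outer trajectory $\zeta_\mu+d$ reads
\[
d'=-f(t,d),\qquad f(t,d):=\int_0^\infty\big(z^{-\alpha}-(z+d)^{-\alpha}\big)\rho\big(t,\zeta_\mu(t)-z\big)\dd z .
\]
The function $f$ is continuous for $t>0$, with $f(t,0)=0$ and $0\le f\le Ct^{\beta-1}$. Restricting the integral to $z<d$ and using \eqref{eq:two}, we get
\[
f(t,d)\ge c\,d^{1-\alpha/2}=c\,d^{1-1/\gamma}\qquad\text{for }t\in[1,2],\ 0\le d\le r_0 .
\]
Fix $T_*\in(1,T)$ and solve backward in time from $d(T_*)=\varepsilon>0$. These solutions are equicontinuous on $[0,T_*]$. For small $\varepsilon$ they satisfy $(d^{1/\gamma})'\le-c$ on a fixed left neighborhood of $T_*$. We let $\varepsilon\to0$ along a subsequence and extend the limit by zero. The result is a solution $d$ with
\[
d=0\ \text{ on }[T_*,\infty),\qquad d(T_*-h)\ge ch^\gamma\ \text{ for small }h>0 .
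\]
For $t:=T_*-h$ we have $|\Delta_h^kd(t)|=d(t)\ge ch^\gamma$. Choose $h$ so small that $[t,t+kh]\subset(1,T)$ and $j\varpi(h)\le c/2$. Then at least one of the outer trajectories $\zeta_\mu$ and $\zeta_\mu+d$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:opt}]
We add thinner and thinner layers, which are caught at earlier and earlier times.

\textbf{Step 1:} \emph{construction.} Let $\mu_0:=\mathbf 1_{[0,1]}$, $b_0:=1$ and $t_0:=2$. Suppose that $\mu_{j-1}\in\mathcal N$, with support $[0,b_{j-1}]$, and $t_{j-1}\in(1,2]$ are given. Lemma \ref{lem:caught}, with $T=t_{j-1}$, provides $\xi_j$, $t_j$ and $h_j$. Set
\[
b_j:=\xi_j(0)\ge b_{j-1},\qquad\sigma_j:=\min\Big\{1,\ 2^{-k}\min_{1\le i\le j}\varpi(h_i)h_i^\gamma\Big\},
\]
and
\[
\mu_j:=(1-\varepsilon_j)\mu_{j-1}+\varepsilon_j\,b_j^{-1}\mathbf 1_{[0,b_j]}\in\mathcal N .
\]
By Lemma \ref{lem:approx}, we can choose $\varepsilon_j\in(0,2^{-j})$ so that
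\begin{equation}\label{eq:close}
|\zeta_{\mu_j}-\xi_j|\le2^{-j}\sigma_j\quad\text{on }[0,2].
\end{equation}
In particular,
\begin{equation}\label{eq:close2}
|\zeta_{\mu_j}-\zeta_{\mu_{j-1}}|\le2^{-j}\sigma_j\quad\text{on }[t_{j-1},2].
\end{equation}

\textbf{Step 2:} \emph{passage to the limit.} Outer trajectories are increasing, so \eqref{eq:close2} gives
\[
b_j\le\xi_j(2)=\zeta_{\mu_{j-1}}(2)\le\zeta_{\mu_0}(2)+1 .
\]
Thus $b_j\uparrow b<\infty$. The densities $\mu_j\le1$ converge uniformly to a probability density $\rho_0\le1$. Since $\rho_0\ge\mu_j\prod_{i>j}(1-\varepsilon_i)$, its support is $[0,b]$. By Lemma \ref{lem:approx}, $\zeta_{\mu_j}\to\zeta:=\zeta_{\rho_0}$.

The sequences $t_j$ and $\sigma_j$ are nonincreasing. By \eqref{eq:close} and \eqref{eq:close2}, we have $|\zeta-\xi_j|\le\sum_{i\ge j}2^{-i}\sigma_i\le\sigma_j$ on $[t_j,2]$. Consequently,
\[
|\Delta_{h_j}^k\zeta(t_j)|\ge j\,\varpi(h_j)h_j^\gamma-2^k\sigma_j\ge(j-1)\,\varpi(h_j)h_j^\gamma\qquad\text{for every }j\ge1 .\qedhere
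\]
\end{proof}

\section{Open problems}\label{sec:open}

Theorems \ref{th:reg} and \ref{th:opt} identify $1/(1-s)$ as the exact regularity exponent of one-dimensional interfaces. They do not answer the following questions.
\begin{enumerate}
\item When $\gamma=1/(1-s)$ is an integer, can $\mathcal C^\gamma$ be replaced by $C^{\gamma-1,1}$, or do logarithmic corrections occur?
\item Estimate \eqref{eq:reg} degenerates at the final time of an interface. At what rate does a vacuum interval close for general $s$?
\item Does the same exponent govern the motion of free boundary points in higher dimensions? Our proof of the growth estimate relies on the ordering of the particles on the line.
\end{enumerate}

\end{document}
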